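\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{setup}{Setup}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\tom}{\tilde\omega}
\newcommand{\hmo}{\hat\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The K\"ahler-Ricci flow and the continuity method]{The K\"ahler-Ricci flow is uniformly asymptotic to the continuity method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with semi-ample canonical bundle and positive Kodaira dimension. We prove that the normalized K\"ahler-Ricci flow and the continuity method of La Nave and Tian, started in the same K\"ahler class, agree at time $t$ up to a factor $1+O(e^{-(1-\delta)t})$ for every $\delta>0$. The estimate is pointwise and holds on all of $X$, singular fibers included. No curvature assumption is made, the canonical model may be singular, and the exponent $1$ cannot be increased. In particular the flow is exponentially close, in the bi-Lipschitz sense, to metrics with Ricci curvature bounded below, and the two families have the same Gromov-Hausdorff limits at every base point and every scale.
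\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup}
We work throughout in the following situation.

\begin{setup}\label{setup}
$(X,\omega_0)$ is a compact connected K\"ahler manifold of dimension $n$, and $K_X$ is semi-ample of Kodaira dimension $m\ge1$. The map $f:X\to Y\subset\mathbb P^N$ is the Iitaka fibration onto the canonical model, $r=n-m$, and $\chi$ is the multiple of the Fubini-Study form with $f^*\chi\in2\pi c_1(K_X)$. We fix a nonempty proper subvariety $S\subset Y$ containing the singular points of $Y$ and the critical values of $f$, and put $Y^\circ=Y\setminus S$, $X^\circ=f^{-1}(Y^\circ)$, $X_y=f^{-1}(y)$.
\end{setup}

Two families of K\"ahler metrics start from $\omega_0$ and exist for all $t\ge0$. One is the K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\partial_t\omega(t)=-Ric(\omega(t))-\omega(t),\qquad\omega(0)=\omega_0.
\end{equation}
The other is the continuity method of La Nave and Tian \cite{LNT}, parametrized as
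\begin{equation}\label{CM}
e^t\tom(t)=\omega_0-(e^t-1)Ric(\tom(t)).
\end{equation}
The metrics $\omega(t)$ and $\tom(t)$ are cohomologous, and $Ric(\tom(t))\ge-2\tom(t)$ for $t\ge1$.

\subsection{Collapsing limits}
Song and Tian \cite{ST12} constructed a generalized K\"ahler-Einstein metric $\omega_Y$ on $Y^\circ$. They conjectured \cite{ST17} that $(X,\omega(t))$ converges in Gromov-Hausdorff topology to the metric completion of $(Y^\circ,\omega_Y)$, and that this space is homeomorphic to $Y$. For $m=1$, and for products of such fibrations, Y.~Zhang \cite{Zh} proved the corresponding statement for $\tom(t)$. He obtained it for $\omega(t)$ under the hypothesis that $Ric(\omega(t))$ is uniformly bounded below.

Bases of any dimension were then treated for the continuity method by Song, Tian and Z.L.~Zhang \cite{STZ} and Sz\'ekelyhidi \cite{Sz}. For the flow, Li and Tosatti \cite{LT2} removed the curvature hypothesis when $Y$ is smooth and the divisorial part of the discriminant has simple normal crossings. Lee, Tosatti and J.~Zhang \cite{LTZ} proved the conjecture in general, and Fong and Liu \cite{FL} gave another proof. L.~Zhang and Z.L.~Zhang \cite{ZZ} proved uniform convergence of the scalar curvature. The metric tensor of the flow has a precise asymptotic description on compact subsets of $X^\circ$ \cite{TWY,HLT}. The global results just listed do not describe it near the singular fibers, and Gromov-Hausdorff convergence does not see the scales at which the fibers collapse.

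\subsection{The flow and the continuity method}
Our main result strengthens the equality of the two Gromov-Hausdorff limits to a pointwise comparison of the metrics on the whole manifold.

\begin{thm}\label{main}
Assume Setup \ref{setup}. For every $\delta>0$ there is a constant $C$ such that
\begin{equation}\label{mainest}
\sup_X|\omega(t)-\tom(t)|_{\tom(t)}\le Ce^{-(1-\delta)t}\qquad\text{for all }t\ge0.
\end{equation}
The same holds if the flow is started from any other K\"ahler metric in $[\omega_0]$. For all $1\le m\le n$ there are examples in which the left hand side is at least $C^{-1}e^{-t}$ for large $t$.
\end{thm}

Thus the Ricci lower bound assumed in \cite{Zh} always holds after an exponentially small bi-Lipschitz change of the metric. We associate to a K\"ahler form $\theta$ the Riemannian metric $2\theta(\cdot,J\cdot)$, whose Laplacian is $\tr_\theta\ddb$.

\begin{cor}\label{cor}
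Assume Setup \ref{setup} and let $0<\delta<1$.
\begin{itemize}
\item[(1)] For any $t_i\to\infty$, $x_i\in X$ and $\lambda_i\ge1$, the sequences $(X,\lambda_i\omega(t_i),x_i)$ and $(X,\lambda_i\tom(t_i),x_i)$ subconverge in pointed Gromov-Hausdorff topology to the same Ricci limit space, with the same renormalized limit measure.
\item[(2)] Let $\mathsf v(s)$ be the volume of an $s$-ball in the simply connected $2n$-dimensional space form of Ricci curvature $-1$. For large $t$, all $x\in X$ and all $0<s\le s'\le1$,
$$\frac{\Vol B_{\omega(t)}(x,s')}{\Vol B_{\omega(t)}(x,s)}\le\big(1+Ce^{-(1-\delta)t}\big)\frac{\mathsf v(s')}{\mathsf v(s)}.$$
\item[(3)] The positive Laplace eigenvalues satisfy $\lambda_k(\omega(t))/\lambda_k(\tom(t))=1+O(e^{-(1-\delta)t})$, uniformly in $k$.
\end{itemize}
\end{cor}

With $\lambda_i=1$, item (1) turns each Gromov-Hausdorff convergence theorem for the continuity method into one for the flow. Theorem \ref{main} comes from a stability property of the Calabi problem near $\tom(t)$.

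\begin{thm}\label{stab}
Assume Setup \ref{setup}. There is $\gamma\in(0,1)$ with the following property. Let $\omega'(t)\in[\tom(t)]$, $t\ge1$, be K\"ahler metrics and put $v=\log(\omega'(t)^n/\tom(t)^n)$. Suppose that $|v|\le Ce^{-at}$ for some $a>0$, and that $\|v\|_{C^k(X,\omega_0)}\le\exp(C_kt^{2-\gamma})$ for every $k$. Then
$$\sup_X|\omega'(t)-\tom(t)|_{\tom(t)}\le e^{-at+o(t)}.$$
\end{thm}

For integral estimates of the metric under a change of volume form, see \cite{GSS}.

\begin{rem}
We do not decide whether $\delta=0$ is allowed in \eqref{mainest}, nor whether $Ric(\omega(t))$ itself is bounded below. From \cite{LTZ} we use the H\"older continuity of the potential of $\omega_Y$, which rests on \cite{Sz}. We do not use their convergence theorem.
\end{rem}

The key step is a bound for $\ddb w$ in terms of $\Delta_{\tom(t)}w$ which loses only a factor $e^{o(t)}$. Its model is the fact that harmonic functions of subquadratic growth on a Calabi-Yau cone are pluriharmonic (Conlon and Hein \cite{CH}, after Cheeger and Tian \cite{CT}). We prove a quantitative version of this fact for heat kernel measures. The error at each scale is controlled by an entropy formula of the type found by Ni \cite{Ni}, modified to discount the collapsed directions. The sum of the squared errors is $O(\log t)$, and only $O(t^{2-\gamma})$ scales matter, so the sum of the errors is $o(t)$.

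\subsection{Organization of this paper}
Section \ref{s2} records known estimates. Section \ref{s3} studies the smooth fibers as they approach $f^{-1}(S)$, and Section \ref{s4} bounds the potentials and the metrics across $f^{-1}(S)$. The Hessian estimate is proved in Section \ref{s5}. The results stated above are proved in Section \ref{s6}.

\section{Properties of the K\"ahler-Ricci flow and the continuity method}\label{s2}

We write $\ep=e^{-t}$, omit $f^*$, and assume that $t$ is large. Constants $C$ do not depend on $t$. If $r=0$, the fibers over $Y^\circ$ are points, and statements about their geometry are to be omitted.

\subsection{Known estimates}
Fix a volume form $\Omega$ with $\ddb\log\Omega=\chi$, and let $\omega_t=\ep\omega_0+(1-\ep)\chi$. Then $\omega=\omega_t+\ddb\varphi$ and $\tom=\omega_t+\ddb\tilde\varphi$, where
\begin{equation}\label{MA}
\dot\varphi+\varphi=\log\frac{\omega^n}{\ep^r\Omega},\quad\varphi(0)=0,\qquad\qquad\tilde\varphi=(1-\ep)\log\frac{\tom^n}{\ep^r\Omega}.
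\end{equation}
Let $\omega_F=\omega_0+\ddb\rho$ be the form on $X^\circ$ which restricts to a Ricci-flat metric on each fiber \cite{Y}, normalized by $\sum_{i=0}^r\int_{X_y}\rho\,\omega_F^i\wedge\omega_0^{r-i}=0$. Put $V_F=\int_{X_y}\omega_0^r$ and $\mu_y=V_F^{-1}\omega_F^r|_{X_y}$. The normalization gives
$$\eta:=V_F^{-1}f_*(\omega_F^{r+1})=V_F^{-1}f_*(\omega_0^{r+1})\ge0.$$
The function $F=\Omega/\big(\binom nm\omega_F^r\wedge\chi^m\big)$ is constant on fibers. By \cite{ST12}, $\omega_Y=\chi+\ddb\psi$ for a bounded $\chi$-plurisubharmonic ($\chi$-psh) function $\psi$, smooth on $Y^\circ$, with
\begin{equation}\label{GKE}
\tbinom nm\omega_Y^m\wedge\omega_F^r=e^\psi\Omega.
\end{equation}
Note that $\psi$ depends on $\omega_0$ only through its class.

\begin{prop}\label{facts}
The following hold for $t\ge1$.
\begin{itemize}
\item[(1)] $|\varphi|+|\dot\varphi|+|\ddot\varphi|+|\tilde\varphi|\le C$. In particular $\omega^n$ and $\tom^n$ are uniformly equivalent to $\ep^r\omega_0^n$.
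\item[(2)] $\chi\le C\omega$ and $\chi\le C\tom$.
\item[(3)] $\diam(X,\tom)\le C$.
\item[(4)] $\psi$ is H\"older continuous, of some exponent $\alpha\in(0,1)$, for the distance of $\mathbb P^N$.
\end{itemize}
\end{prop}
\begin{proof}
For the flow, (1) and (2) are in \cite{ST16,ZhZ}; the bound for $\ddot\varphi$ is the scalar curvature bound. For the continuity method see \cite[Section 2]{Zh}: they follow from \cite{DP,EGZ} and the Schwarz lemma. Item (3) is in \cite{FGS}, and (4) is \cite[Theorem 3.1 and Section 3.2]{LTZ}.
\end{proof}

We need the classical higher order estimates with polynomial dependence on the data.

\begin{lem}\label{reg}
Let $\Lambda\ge2$, and let $\omega'$ be a K\"ahler metric with $\Lambda^{-1}\omega_0\le\omega'\le\Lambda\omega_0$. Assume either that $\|Ric(\omega')+a\omega'\|_{C^{k+1}(\omega_0)}\le\Lambda$ for a constant $a\in[0,2]$, or that $\omega'=\omega(t)$ and the bounds on the metric hold on $[t-1,t]$. Then $\|\omega'\|_{C^k(\omega_0)}\le\Lambda^{C_k}$.
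\end{lem}
\begin{proof}
All constants in Calabi's third order estimate are polynomial in $\Lambda$; see \cite{Y}, and \cite{ShW} for the flow. This is the case $k=1$. Hence, after a linear change of coordinates, the metric is $C^1$-close to the Euclidean one at scale $\Lambda^{-C}$. Interior elliptic or parabolic estimates at that scale give the rest.
\end{proof}

\subsection{Auxiliary Monge-Amp\`ere equations}
Let $(V,\theta)$ be a compact connected K\"ahler manifold of dimension $d$. Call a probability measure $\mu$ \emph{$A$-tame} for $\theta$ if $\int e^{-\phi/A}d\mu\le2$ for all $\theta$-psh $\phi$ with $\sup\phi=0$. Call $\theta$ itself $A$-tame if its normalized volume form is. Every fixed metric is tame for some $A$, by Skoda's uniform integrability. Suppose $\mu$ is $A$-tame. By Jensen's inequality, a probability measure $\mu'\le e^T\mu$ is $(1+2T)A$-tame, and $\mu$ is $3(A+\osc u)$-tame for a K\"ahler form $\theta+\ddb u$.

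\begin{lem}\label{aux}
The following hold with $C=C(d)$.
\begin{itemize}
\item[(1)] If $\theta+\ddb\zeta$ is K\"ahler and its normalized volume form is $A$-tame for $\theta$, then $\osc\zeta\le CA$.
\item[(2)] Let $\theta$ be $A$-tame and let $E$ be a compact set of normalized volume at most $e^{-T}$, $T\ge1$. There is a K\"ahler form $\theta+\ddb\zeta$ with $0\le\zeta\le CAT$ and $(\theta+\ddb\zeta)^d\ge\frac12e^T\theta^d$ on $E$.
\item[(3)] If $\theta$ is $A$-tame, then $\lambda_1(V,\theta)\ge(CA)^{-1}$.
\end{itemize}
\end{lem}
\begin{proof}
Item (1) is Ko\l odziej's estimate \cite{Ko}, in the form \cite[Theorem A]{GL}, applied to $\theta/A$. For (2), choose a smooth positive density of mean $1$ which is at most $2e^T$ everywhere and at least $\frac12e^T$ on $E$. Then apply Yau's theorem and (1).

For (3) we adapt arguments from \cite{GPSS,GT}. Let $\Delta h=-\lambda h$ with $\lambda>0$ and $\max h=\max|h|=1$, and let $E=\{h\ge\frac12\}$. If $E$ has normalized volume at most $2^{-d-1}$, then (2) gives $0\le\zeta\le CA$ with $\Delta\zeta\ge1$ on $E$. The maximum of $h+2\lambda\zeta$ is then attained outside $E$, so $1\le\frac12+C\lambda A$. Otherwise $\fint h^2\ge C^{-1}$. Solve $(\theta+\ddb\zeta)^d=(1+h/4)\theta^d$ with $|\zeta|\le CA$. Then $\Delta\zeta\ge\log(1+h/4)\ge h/4-h^2/16$. Multiplying by $1+h\ge0$ and averaging gives $C\lambda A\ge-\lambda\fint h\zeta\ge\frac18\fint h^2$.
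\end{proof}

\section{Estimates on the smooth fibers}\label{s3}

\subsection{A general result}
Let $\omega_M$ be the sum of $\omega_0$ and the Euclidean form on $M=X\times\mathbb C^N$. The next lemma will be applied to fibers, and later to thin tubes around singular fibers.

\begin{lem}\label{harn}
Let $V\subset M$ be a locally closed complex submanifold of dimension $d\ge1$ and volume at most $C_0$, whose second fundamental form is bounded by $e^{T/2}$, with $T$ larger than a fixed constant. Let $V_0\subset V$ be compact and connected, and assume that $V\cap B_M(x,1)$ is closed in $B_M(x,1)$ for all $x\in V_0$. Let $h$ be a locally Lipschitz function and $\Theta$ a smooth closed $(1,1)$-form on $V$ with
$$\sqrt{-1}\partial h\wedge\bar\partial h\le\Theta,\qquad\int_V\Theta\wedge\omega_M^{d-1}\le\mathfrak m.$$
Denote by $h_x$ the mean of $h$ on the intrinsic ball $D_x=B_V(x,e^{-T})$. Then $|h_x-h_{x'}|\le C\sqrt{\mathfrak mT}$ for $x,x'\in V_0$, where $C$ depends only on $(M,\omega_M)$ and $C_0$.
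\end{lem}
\begin{proof}
Put $\sigma=e^{-T}$. For $x\in V_0$, the ball $B_V(x,4\sigma)$ is a $C^1$-small graph over its tangent plane. Take holomorphic coordinates $w$ on $M$ centered at $x$, and a cutoff $\kappa$ at a fixed scale, supported in $B_M(x,\frac12)$. For a small fixed $a>0$, let $\zeta=a\kappa\log(|w|^2+\sigma^2)$. Then $|\zeta|\le CT$, the form $\omega_\zeta=\omega_M+\ddb\zeta$ is positive, and $\omega_\zeta\ge C^{-1}\sigma^{-2}\omega_M$ on $D_x$. For $R_i=\omega_\zeta^i\wedge\omega_M^{d-1-i}$, Stokes' theorem gives
$$\int_V\Theta\wedge R_i\le\mathfrak m,\qquad\int_V\sqrt{-1}\partial\zeta\wedge\bar\partial\zeta\wedge R_i\le CT.$$
The first bound with $i=d-1$ and the Poincar\'e inequality yield $\fint_{D_x}|h-h_x|\le C\sqrt{\mathfrak m}$. If $q\ge0$ is bounded and $\sqrt{-1}\partial q\wedge\bar\partial q\le\Theta$, then integration by parts and the Cauchy-Schwarz inequality yield
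\begin{equation}\label{mean}
C^{-1}\fint_{D_x}q\le\int_Vq\,\omega_\zeta^d\le\int_Vq\,\omega_M^d+C\sqrt{\mathfrak mT}.
\end{equation}

The values $h_x$, $x\in V_0$, form an interval. Divide it into $k$ intervals of equal length $2W$, with midpoints $a_i$, and put $q_i=(W-|h-a_i|)_+$. Since $\sum q_i\le W$, some $q_i$ has $\int_Vq_i\,\omega_M^d\le CW/k$. Apply \eqref{mean} to it at a point with $h_x=a_i$. We get $W\le CW/k+C\sqrt{\mathfrak mT}$, and it suffices to fix $k\ge2C$.
\end{proof}

On the same balls, the local integrability theorem \cite[Theorem 4.4.5]{Ho} gives the following. If $\phi\le0$ is $\omega_M$-psh on $V$ and $A\ge1$, then
\begin{equation}\label{skoda}
\sup_{D_x}\phi\ge-A\quad\Longrightarrow\quad\fint_{D_x}e^{-\phi/(CA)}\le C.
\end{equation}

\subsection{The semi-flat form}
Let $\ell=1-\log\mathrm{dist}(\cdot,S)\ge1$, with the distance of $\mathbb P^N$ scaled to have diameter $1$. The function $e^{\ell/C}$ is integrable on $X$ for large $C$. Put $j_0=\omega_0^r\wedge\chi^m/\omega_0^n$. Locally $j_0$ is comparable to the sum of the squared moduli of the $m\times m$ minors of $df$, so the \L ojasiewicz inequality gives $e^{-C\ell}\le j_0\le C$. It follows that $|\log F|\le C\ell$, and that the second fundamental form of $X_y$ is at most $e^{C\ell}$. The density $\mu_y/\omega_0^r$ is proportional to $\Omega/(j_0\omega_0^n)$, so its logarithm is bounded by $C\ell$ and has gradient at most $e^{C\ell}$ on $X_y$.

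For one-parameter degenerations, estimates like the following are due to Y.~Li \cite{Li}, Li and Tosatti \cite{LT1} and Cao \cite{Ca}.

\begin{lem}\label{fiber}
For $y\in Y^\circ$, the measure $\mu_y$ is $C\ell(y)$-tame for $\omega_0|_{X_y}$. Moreover $|\rho|\le C\ell$ and $\diam(X_y,\omega_F)^2\le C\ell(y)$.
\end{lem}
\begin{proof}
Take $V=V_0=X_y$, and let $T$ be a large fixed multiple of $\ell(y)$. Let $\phi$ be $\omega_0$-psh on $X_y$ with $\sup\phi=0$. By decreasing approximation we may assume that it is smooth. The function $h=\log(T-\phi)$ satisfies $\sqrt{-1}\partial h\wedge\bar\partial h\le\omega_0/T-\ddb h$, so Lemma \ref{harn} applies with $\mathfrak m=C/T$. At a maximum point of $\phi$, \eqref{skoda} gives $h_x\le\log T+C$. This therefore holds for all $x$, and so $\sup_{D_x}\phi\ge-CT$ for all $x$.

The density of $\mu_y$ varies by a bounded factor on each $D_x$. Summing \eqref{skoda} over a cover of bounded overlap gives $\int e^{-\phi/(CT)}d\mu_y\le C$, and tameness follows from Jensen's inequality. Lemma \ref{aux}(1) now bounds $\osc_{X_y}\rho$, and hence $|\rho|$. So $\omega_F|_{X_y}$ is $C\ell$-tame, and its first eigenvalue is at least $(C\ell)^{-1}$. Since it is Ricci-flat, $\lambda_1\le C\diam^{-2}$ by \cite{Ch}.
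\end{proof}

Call a vector horizontal if it is $\omega_F$-orthogonal to the fiber, and identify horizontal vectors with their images in $TY^\circ$. Write $\omega_F=\omega_V+\mathsf c$, where $\omega_V\ge0$ annihilates horizontal vectors and $\mathsf c$ annihilates vertical ones. A bar will denote the fiberwise $\mu_y$-mean, so that $(r+1)\bar{\mathsf c}=\eta\ge0$. The Weil-Petersson form is $\omega_{WP}=\chi+Ric(\chi)-\ddb\log F\ge0$. Braun, Choi and Schumacher \cite{BCS} showed that $\Delta_{\omega_F}\mathsf c\le\omega_{WP}$ on each fiber, and deduced a lower bound for $\mathsf c$ from one for the Green function. The normalized Green function of a Ricci-flat metric is at least $-C\diam^2$ \cite[Theorem 3.2]{BM}. Hence Lemma \ref{fiber} gives
\begin{equation}\label{bcs}
\mathsf c\ge-C\ell\,\omega_{WP}.
\end{equation}

\begin{lem}\label{barrier}
There is a smooth function $G$ on $Y^\circ$ with $\ell\le-G\le C\ell$ and $\eta+\omega_{WP}\le C\omega_Y+\ddb G$.
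\end{lem}
\begin{proof}
Take a projective resolution $\hat Y\to Y$ which is an isomorphism over $Y^\circ$. It has a K\"ahler form $\hat\chi$ equal to $\chi+\ddb G_0$ on $Y^\circ$, where $G_0$ is a small multiple of the logarithm of the norm of a section defining an exceptional divisor. Thus $|G_0|\le C\ell$. Pushing forward from a resolution of the graph of $X\dashrightarrow\hat Y$, we extend $\eta$ to a closed positive current on $\hat Y$. Write it as a smooth form plus $\ddb G_1$, with $G_1\le0$ quasi-psh.

The mean of $G_1$ on a ball of small radius $\sigma$ is at least $C\log\sigma$, since $e^{-G_1/C}$ is integrable. Also $|\ddb G_1|_{\hat\chi}\le e^{C\ell}$ on $Y^\circ$, by the lower bound for $j_0$. Taking $\sigma=e^{-C'\ell(y)}$ with $C'$ large gives $G_1(y)\ge-C\ell(y)$. Since $Ric(\chi)\le C\chi$ by the Gauss equation, we obtain
$$\eta+\omega_{WP}\le C\chi+\ddb G_2,\qquad G_2=CG_0+G_1-\log F,\qquad|G_2|\le C\ell.$$
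Add to $G_2$ a large multiple of $\log\sum|s_i|^2$, where the $s_i$ are homogeneous polynomials of equal degree defining $S$, measured in the Fubini-Study norm. Finally use $\chi=\omega_Y-\ddb\psi$ and subtract a constant.
\end{proof}

\section{Estimates across the singular fibers}\label{s4}

In this section $(\hmo,\hat\varphi)$ denotes either $(\omega,\varphi)$ or $(\tom,\tilde\varphi)$.

\subsection{The potentials}

\begin{prop}\label{pot}
The function $u=e^t(\hat\varphi-(1-\ep)\psi)$ satisfies $|u|\le Ct^2$ on $X$.
\end{prop}
\begin{proof}
On $X^\circ$ we have $\hmo=(1-\ep)\omega_Y+\ep\omega_F+\ep\ddb(u-\rho)$. Put $Q=e^t\log\big(\hmo^n/(\ep^re^\psi\Omega)\big)$. Then \eqref{MA} reads $\dot u=Q$ for the flow, and $u=(1-\ep)Q$ for the continuity method.

\emph{Step 1.} For a large fixed $K$, we claim that
\begin{equation}\label{thin}
\sup_Xu\le\sup_{\{-G\le Kt\}}u+C,\qquad\inf_Xu\ge\inf_{\{-G\le Kt\}}u-Ct.
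\end{equation}
The compact set $E=\{-G\ge Kt\}\cup f^{-1}(S)$ has $\omega_0$-volume at most $Ce^{-Kt/C}$. Since $\hat\varphi$ is $C\omega_0$-psh and $\psi$ is H\"older continuous, $u(x)$ exceeds its mean on the coordinate ball of radius $e^{-t/\alpha}$ by at most $C$. As $|u|\le Ce^t$, the contribution of $E$ to this mean is negligible for large $K$. This proves the first inequality.

For the second, apply Lemma \ref{aux}(2) to $\omega_0$ and $E$, with $T=(m+1)t$. At a minimum point of $u-\zeta$, the smooth function $\hat\varphi-\ep\zeta$ touches $(1-\ep)\psi$ from above, up to a constant. Since $\psi$ is $\chi$-psh, we have $\hmo\ge\ep(\omega_0+\ddb\zeta)$ there. If the point were in $E$, we would get $C\ep^r\ge\ep^ne^{(m+1)t}$, which is false. So it lies outside $E$, and the claim follows from $0\le\zeta\le Ct$.

\emph{Step 2.} Let $L=2Kt$. On $\{-G\le L\}$ define, for a large fixed $A$,
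$$u_-=u-\rho-ALG,\qquad u_+=\overline{u-\rho}+ALG.$$
We regard $u_+$ as a function on the base. At a point where $\ddb u_-\ge0$, Lemma \ref{barrier} and \eqref{bcs} give $\hmo\ge(1-C\ep L)\omega_Y+\ep\omega_V$. By \eqref{GKE},
\begin{equation}\label{Qlow}
Q\ge-CL\quad\text{wherever }\ddb u_-\ge0.
\end{equation}
Next, let $\hmo_H$ be the restriction of $\hmo$ to horizontal vectors, and let $\beta>0$ be the trace of $\hmo|_{X_y}$ with respect to $\omega_F|_{X_y}$ (with $\beta=0$ if $r=0$). Then $\bar\beta=r\ep$. Computing $V_F^{-1}f_*(\hmo\wedge\omega_F^r)$ in two ways gives
$$\overline{\hmo_H}+\overline{\beta\mathsf c}=(1-\ep)\omega_Y+\ep\eta+\ep\ddb\,\overline{u-\rho}.$$
Hence $\overline{\hmo_H}\le(1+C\ep L)\omega_Y+\ep\ddb u_+$, again by Lemma \ref{barrier} and \eqref{bcs}. The determinant of a positive Hermitian matrix is at most the product of the determinants of its diagonal blocks. With $\log s\le s-1$, this gives $\ep Q\le(\tr_{\omega_Y}\hmo_H-m)+(\beta/\ep-r)$. Taking means,
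\begin{equation}\label{Qup}
\bar Q\le\Delta_{\omega_Y}u_++CL.
\end{equation}

\emph{Step 3.} On $\{-G\le L\}$, Lemma \ref{fiber} gives $|\rho|\le CL$ and $\sup_{X_y}u\le\bar u+CL$. So \eqref{thin} implies
\begin{equation}\label{inner}
\max u_+\ge\sup_Xu-CL-\tfrac12AL^2,\qquad\min u_-\le\inf_Xu+CL+\tfrac12AL^2.
\end{equation}
On $\{-G=L\}$ we have $u_+\le\sup_Xu+CL-AL^2$ and $u_-\ge\inf_Xu-CL+AL^2$. Thus, for $t\ge t_0$, both extrema are attained only in $\{-G<L\}$.

For the continuity method, \eqref{Qlow} and \eqref{Qup} now give $\min u_-\ge-CL$ and $\max u_+\le CL$. For the flow, since $G<0$, they give $\dot u_-\ge-Ct$ at spatial minima and $\dot u_+\le Ct$ at spatial maxima. The maximum principle then gives $\min u_-\ge-Ct^2$ and $\max u_+\le Ct^2$. In both cases \eqref{inner} finishes the proof.
\end{proof}

\subsection{The metrics}
Proposition \ref{pot} would bound the metrics by $e^{Ct^2}$. This is too weak for Section \ref{s5}, so we first show that the oscillation of the potential decays on thinner tubes around a fiber.

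\begin{prop}\label{metric}
There is $\gamma\in(0,1)$ such that, with $T_*=t^{2-\gamma}$, we have $e^{-CT_*}\omega_0\le\hmo\le e^{CT_*}\omega_0$ on $X$.
\end{prop}
\begin{proof}
Fix $x\in X$. Let $z$ be unitary affine coordinates on $\mathbb P^N$ centered at $f(x)$, and let $\chi_0$, a multiple of $\log(1+|z|^2)$, be the potential of $\chi$. Let $U(T)$ be the component of $\{|z|<e^{-T}\}\subset X$ containing $x$. Put $\phi=e^t(\hat\varphi+(1-\ep)\chi_0)$, so that $\hmo=\ep(\omega_0+\ddb\phi)$, and let $\mathcal O(T)=\osc_{U(T)}\phi$. Propositions \ref{pot} and \ref{facts}(4) give $\mathcal O(t/\alpha)\le Ct^2$. We claim that, for a uniform $\vartheta\in(0,1)$,
\begin{equation}\label{decay}
\mathcal O(4T)\le\vartheta\,\mathcal O(T)+T\qquad\text{for all }T\ge t/\alpha.
\end{equation}

\emph{Step 1: a sublevel set is small.} Subtract a constant so that $\sup_{U(T)}\phi=0$, and put $A=T-\sup_{U(4T)}\phi\ge T$. For a large constant $B$ let
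$$\phi'=\log\tfrac12\big(e^\phi+\exp(-e^BA)\big),\qquad h=\log(1-\phi'/A),\qquad\Theta=\omega_0/A-\ddb h.$$
On $U(T)$ the function $\phi'\le0$ is $\omega_0$-psh, $0\le h\le B+1$, and $\sqrt{-1}\partial h\wedge\bar\partial h\le\Theta$.

Let $V\subset M$ be the graph of $2e^{2T}z$ over $U(2T)$, and let $V_0$ be the part over $\overline{U(3T)}$. Then $V$ is closed in $X\times\{|w|<2\}$, and its second fundamental form is at most $Ce^{2T}$. Put $\lambda=\log(|z|^2+e^{-4T})$. The form $\omega_1=\omega_0+\ddb\lambda$ extends to a K\"ahler form on $X$ in a fixed class, and $\omega_M|_V\le C\omega_1$. So $V$ has bounded volume.

The function $\xi=\max(\lambda,-3T)-\lambda$ has compact support in $U(T)$. It satisfies $0\le\xi\le T$, and $\xi\ge T/2$ on $U(2T)$. Moreover $\ddb\xi$ is the restriction of a difference of closed positive currents on $X$ in a fixed class. Therefore
$$\frac T2\int_{U(2T)}\Theta\wedge\omega_1^{n-1}\le\int_{U(T)}\Big(\frac\xi A\,\omega_0-h\,\ddb\xi\Big)\wedge\omega_1^{n-1}\le CB.$$
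Apply Lemma \ref{harn} with $\mathfrak m=CB/T$ and radius $\sigma=e^{-10nT}$. The local means of $h$ on $V_0$ differ by at most $C\sqrt B$. At some point of $U(4T)$ we have $\phi'\ge-2A$, and there the local mean is at most $C$ by \eqref{skoda}. Fix $B$ so large that all the local means are at most $B-1$.

On $E=\overline{U(3T)}\cap\{\phi\le-e^BA\}$ we have $h\ge B$. The Poincar\'e inequality, summed over a cover of $V_0$ by $\sigma$-balls of bounded overlap, gives $\Vol_{\omega_0}E\le C\sigma^2\mathfrak m$. In particular the normalized volume of $E$ is at most $e^{-10nT}$.

\emph{Step 2: a pointwise lower bound.} By Lemma \ref{aux}(2), there is $0\le\zeta\le CT$ with $(\omega_0+\ddb\zeta)^n\ge\frac12e^{10nT}\omega_0^n$ on $E$. Consider $\phi-\zeta+e^{7T}|z|^2$ on $\overline{U(3T)}$. It is nonpositive at $x$, and at least $e^T-CT^2>0$ on the boundary. So it has an interior minimum. At that point Proposition \ref{facts}(2) gives $\omega_0+\ddb\zeta\le Ce^{7T}\hmo$, and so $(\omega_0+\ddb\zeta)^n\le Ce^{7nT}\omega_0^n$. The point therefore lies outside $E$. It follows that $\phi\ge-C_1A$ on $U(4T)$, with $C_1$ uniform. Hence
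$$\mathcal O(4T)\le C_1A\le C_1\big(T+\mathcal O(T)-\mathcal O(4T)\big),$$
which proves \eqref{decay}.

Write $\vartheta=4^{-p}$. Iterating \eqref{decay} gives $\mathcal O(T)\le C(t/T)^pt^2+CT$. With $\gamma=p/(1+p)$ we obtain $\mathcal O(T_*)\le CT_*$.

\emph{Step 3: the Schwarz lemma.} Let $a=1$ for the flow and $a=0$ for the continuity method. We work at times $t'\in[t-ae^{-2T_*},t]$, with $\Box=a\partial_{t'}-\Delta_{\hmo}$, on the part of $U(T_*)$ where $\kappa=1-e^{2T_*}(|z|^2+t-t')$ is positive. For the flow $|\dot\phi|\le Ce^t$, so in both cases $\phi$ oscillates by at most $CT_*$ on this region. The Chern-Lu inequality and Proposition \ref{facts} give
$$\Box\log\tr_{\hmo}\omega_0\le C\tr_{\hmo}\omega_0+C,\qquad\Box\phi\ge\tr_{\hmo}\omega_0-Ce^t,\qquad\Box\log\kappa\le Ce^{2T_*}\kappa^{-2}.$$
So, for large $C_2$, we have $\kappa^2\tr_{\hmo}\omega_0\le Ce^{2T_*}$ at a maximum of $\log(\kappa^2\tr_{\hmo}\omega_0)-C_2\phi$. Thus $\tr_{\hmo}\omega_0\le e^{CT_*}$ at $(x,t)$. The upper bound for $\hmo$ follows from the bound for $\hmo^n$.
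\end{proof}

Call a family of tensors \emph{moderate} if its $C^k(X,\omega_0)$-norm is at most $e^{C_kT_*}$ for each $k$. By Lemma \ref{reg}, the metrics $\omega$, $\tom$ and their inverses are moderate. By \eqref{KRF}, so are all time derivatives of $\omega$.

\section{A complex Hessian estimate}\label{s5}

In this section $g$ is the Riemannian metric of $\tom(t)$, so $Ric_g\ge-g$, and $\Delta$ is its Laplacian.

\begin{prop}\label{hess}
If $w$ is a smooth real function with $\|\ddb w\|_{C^1(\omega_0)}\le e^{KT_*}$, then
$$\sup_X|\ddb w|_g\le\exp\big(C_K\sqrt{T_*\log t}\,\big)\sup_X|\Delta w|+e^{-T_*}.$$
In particular the factor on the right is $e^{o(t)}$.
\end{prop}

\subsection{Heat kernel measures}
Fix $x\in X$ and put $\varrho=d_g(x,\cdot)$. Let $P_\tau=e^{\tau\Delta}$, and let $\nu=\nu_\tau=e^{-\Phi}dV_g$ be the heat kernel measure at $x$. For $0<\tau\le2$ we use the following standard consequences of the Ricci lower bound \cite{LY,Ha,BGL}:
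\begin{gather}
-C\le\Phi-\log\Vol B(x,\sqrt\tau)\le C(1+\varrho^2/\tau),\qquad\int\varrho^2d\nu\le C\tau,\label{h1}\\
\tau|\nabla\Phi|^2\le C(1+\varrho^2/\tau),\label{h2}\\
\tau|\nabla P_\tau q|^2\le CP_\tau(q^2),\qquad\tau\|\Delta P_\tau q\|_\infty\le C\|q\|_\infty,\label{h3}\\
2\int q^2d\nu\le\frac\tau2\int|\nabla q|^2d\nu+C\Big(\int|q|\,d\nu\Big)^2.\label{h4}
\end{gather}
The last one follows from the logarithmic Sobolev inequality for $\nu$, because the entropy of $q^2$ is at least $2\|q\|_2^2\log(\|q\|_2/\|q\|_1)$ by Jensen's inequality.

We first show that above the scale of the fibers, $\nu$ is almost a superposition of their Riemannian volumes. On $X^\circ$, let $\Pi$ be the $g$-orthogonal projection to the tangent spaces of the fibers. Put $\tau_1=\ep t^{11}$.

\begin{lem}\label{disint}
Assume $r\ge1$. For $\tau_1\le\tau\le1$ there is a measurable function $0\le b\le1$ on $X$, vanishing off $X^\circ$, such that
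\begin{itemize}
\item[(1)] $\int(1-b)\,d\nu\le C/t$;
\item[(2)] $\int b\,\langle\nabla^2\Phi,\Pi\rangle\,d\nu=0$;
\item[(3)] $\int b\,|\Pi\xi|^2d\nu\le C\ep t^4\int|\nabla\xi|^2d\nu$ for every vector field $\xi=J\nabla w-\nabla q$, with $w,q$ smooth functions.
\end{itemize}
\end{lem}
\begin{proof}
For the intrinsic geometry of a fiber with $\ell(y)\le t^2$ we have
\begin{equation}\label{fibgeo}
\diam(X_y,\tom)\le Ct\sqrt\ep,\qquad\lambda_1(X_y,\tom)\ge(C\ep t^4)^{-1}.
\end{equation}
For the first bound, apply Lemma \ref{harn} to a distance function, with $\Theta=C\tom$, $\mathfrak m=C\ep$ and $T=Ct^2$. By Proposition \ref{metric}, this function differs from its local means by less than $\sqrt\ep$. For the second, note that $e^t\tom=\omega_0+\ddb u$ on $X_y$ with $|u|\le Ct^2$, and that its normalized volume form is at most $e^{Ct^2}\mu_y$. So it is $Ct^4$-tame by Lemma \ref{fiber}, and Lemma \ref{aux}(3) applies.

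Let $j=\tom^r\wedge\chi^m/\tom^n$, which is a constant multiple of $|\Lambda^mdf|^2$. The Bochner formula for this holomorphic section gives $\Delta\log j\ge-C-C\tr_{\tom}\chi\ge-C$ in the sense of distributions. Proposition \ref{metric} gives $|\log j|\le C(t^2+\ell)$. For times in $[\ep,2]$, every heat kernel measure is at most $e^{Ct}\omega_0^n$, by \eqref{h1}, volume comparison and Proposition \ref{facts}. Since $e^{\ell/C}$ is integrable, for such times $s$ we get
$$P_s\big((\log j)^2\big)\le Ct^4,\qquad\nu_s(\{\ell>t^2\})\le1/t.$$
Put $\tau'=\ep t^8$ and $H=P_{\tau'}\log j+C\tau'$, so that $H\ge\log j$. By \eqref{h3},
$$\int(H-\log j)\,d\nu_\tau=C\tau'+\int_\tau^{\tau+\tau'}(\Delta P_s\log j)(x)\,ds\le Ct^2\frac{\tau'}\tau\le\frac Ct.$$
By \eqref{h2}, \eqref{h3} and \eqref{fibgeo}, at each point of a fiber with $\ell(y)\le t^2$ we have
$$\osc_{X_y}H\le\frac Ct,\qquad\osc_{X_y}\Phi\le\frac Ct\Big(1+\frac\varrho{\sqrt\tau}\Big).$$
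On these fibers define $b=je^\Phi\min_{X_y}e^{-\Phi-H}$, and let $b=0$ elsewhere. On them $b\le je^{-H}\le1$ and
$$1-b\le-\log b\le H-\log j+\osc_{X_y}H+\osc_{X_y}\Phi.$$
This proves (1).

The measure $b\,d\nu$ is $\tom^r\wedge\chi^m$ times a function on $Y$. So it suffices to check (2) and (3) on each fiber, with its Riemannian volume. The fibers are minimal, hence $\langle\nabla^2\Phi,\Pi\rangle=\Delta_{X_y}\Phi$, which gives (2). For the same reason, $\Delta_{X_y}q$ and $\Delta_{X_y}w$ are, up to sign, the traces of $\nabla\xi$ and $\nabla(J\xi)$ along the fiber. Therefore
$$\int_{X_y}|\Pi\xi|^2=\int_{X_y}\big(|\Pi\nabla w|^2+|\Pi\nabla q|^2\big)\le\frac C{\lambda_1(X_y,\tom)}\int_{X_y}|\nabla\xi|^2,$$
and (3) follows from \eqref{fibgeo}.
\end{proof}

Set $b=0$ if $\tau<\tau_1$ or $r=0$. We measure the deviation from a cone at scale $\sqrt\tau$ by
$$W=\tau\nabla^2\Phi-\tfrac12(g-b\,\Pi),\qquad s(\tau)^2=\int|W|^2d\nu.$$

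\begin{lem}\label{entropy}
For every $0<\tau_0\le\tau_1$ we have $\int_{\tau_0}^1s(\tau)^2\,d\tau/\tau\le C\log t$.
\end{lem}
\begin{proof}
Let $\mathcal E=\int\Phi\,d\nu$ and $I=\int|\nabla\Phi|^2d\nu=\int\Delta\Phi\,d\nu$. Then $\tau I\le C$ and $\mathcal E'=I$, and the Bochner formula gives $I'=-2\int\big(|\nabla^2\Phi|^2+Ric(\nabla\Phi,\nabla\Phi)\big)d\nu$ (see \cite{Ni}). By Lemma \ref{disint}(2),
$$2s^2=2\tau^2\int|\nabla^2\Phi|^2d\nu-2\tau I+m+r\int(1-b)^2d\nu.$$
Consequently
$$\frac{2s^2}\tau\le-(\tau I)'-\mathcal E'+C+\frac m\tau+\frac r\tau\int(1-b)\,d\nu.$$
By \eqref{h1}, volume comparison and Proposition \ref{facts}, we have $\mathcal E(\tau_0)\le n\log\tau_0+C$ and $\mathcal E(1)\ge-rt-C$. Integrating and using Lemma \ref{disint}(1), we find
$$2\int_{\tau_0}^1s^2\frac{d\tau}\tau\le C+rt+n\log\tau_0+m\log\frac1{\tau_0}+r\log\frac{\tau_1}{\tau_0}=C+11r\log t.\qedhere$$
\end{proof}

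\subsection{A spectral inequality}
Write $\dv_\nu\xi=\dv\xi-\langle\nabla\Phi,\xi\rangle$.

\begin{lem}\label{korn}
Let $0<\tau\le1$, and let $\xi=J\nabla w-\nabla q$ satisfy $\dv_\nu\xi=0$. Then
$$2\tau\int|\nabla\xi|^2d\nu\ge(1-\Psi)\int|\xi|^2d\nu,\qquad\Psi(\tau)=C\Big(s(\tau)+\tau+\frac{\ep t^4}\tau1_{\{\tau\ge\tau_1\}}\Big).$$
\end{lem}
\begin{proof}
All integrals are taken against $\nu$. Put $p=|\xi|$, and normalize so that $\int p^2=1$. Let $\kappa=(1+sp^2)^{-1}$ and $h=p^2\sqrt\kappa$. Direct computation gives
$$|\nabla(\kappa\xi)|\le\kappa|\nabla\xi|,\qquad\kappa p^2=p^2-sh^2,\qquad(1-\kappa)|\nabla\xi|^2\ge\tfrac s4|\nabla h|^2.$$
Differentiating $\dv_\nu\xi=0$ gives $(\nabla_k-\Phi_k)\nabla_i\xi_k=(R_{ik}+\Phi_{ik})\xi_k$. Pair this with $\kappa\xi_i$ and integrate by parts:
$$\int\kappa\,(Ric+\nabla^2\Phi)(\xi,\xi)=-\int\nabla_i\xi_k\,\nabla_k(\kappa\xi_i)\le\int\kappa|\nabla\xi|^2.$$
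Now substitute $2\tau\nabla^2\Phi=g-b\Pi+2W$, and use $2\int|W|\kappa p^2\le2s\|h\|_2\le s+s\int h^2$. We obtain
$$2\tau\int|\nabla\xi|^2+\int b|\Pi\xi|^2\ge1-2\tau-s+s\Big(\frac\tau2\int|\nabla h|^2-2\int h^2\Big).$$
Since $\int h\le1$, the last bracket is at least $-C$ by \eqref{h4}. Lemma \ref{disint}(3) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hess}]
Let $M_w=\sup|\Delta w|$, which we may assume is positive. The Green function bound \cite{BM} gives $\osc w\le CM_w$. Then \eqref{h3} and the identity $w=P_1w-\int_0^1P_\tau\Delta w\,d\tau$ give $|\nabla w|\le CM_w$. Define
$$\mathcal N(\tau)=\min_q\int|J\nabla w-\nabla q|^2d\nu_\tau.$$
The minimizing field $\xi=\xi_\tau$ depends smoothly on $\tau$ and satisfies $\dv_\nu\xi=0$. So it is $L^2(\nu)$-orthogonal to all gradients, including $\partial_\tau\xi$ and $\nabla\Delta q$. The Bochner formula therefore gives
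$$\mathcal N'=\int\Delta|\xi|^2d\nu=2\int\big(|\nabla\xi|^2+Ric(\xi,\xi)+\langle J\nabla\Delta w,\xi\rangle\big)d\nu.$$
We have $\int\langle J\nabla\Delta w,\xi\rangle d\nu=\int\Delta w\,\dv_\nu(J\xi)\,d\nu$ and $\dv(J\xi)=-\Delta w$. Since $\tau I\le C$, it follows that
\begin{equation}\label{Nprime}
\mathcal N'\ge2\int|\nabla\xi|^2d\nu-2\mathcal N-2M_w^2-CM_w\sqrt{\mathcal N/\tau}.
\end{equation}
Put $\Xi=(\mathcal N/\tau+M_w^2)^{1/2}$. Then $\Xi(1)\le CM_w$, and Lemma \ref{korn} and \eqref{Nprime} give
$$\tau\,\Xi'\ge-C\Psi\,\Xi-CM_w.$$
Take $\tau_0=e^{-K'T_*}$, with $K'$ large depending on $K$. By Lemma \ref{entropy} and the Cauchy-Schwarz inequality, $\int_{\tau_0}^1\Psi\,d\tau/\tau\le C\sqrt{K'T_*\log t}$. Gronwall's lemma now gives $\Xi\le\Lambda M_w$ on $[\tau_0,1]$, where $\Lambda=\exp(C_K\sqrt{T_*\log t})$.

Integrating \eqref{Nprime} over $[\tau_0,2\tau_0]$, we find $\tau$ in this interval with $\int|\nabla\xi|^2d\nu_\tau\le C\Lambda^2M_w^2$. The antisymmetric part of $\nabla\xi$ is a fixed multiple of $\ddb w$, so $\int|\ddb w|\,d\nu_\tau\le C\Lambda M_w$. Since $\tom$ and its inverse are moderate, $|\ddb w|_g$ has Lipschitz constant at most $e^{(K+C)T_*}$. By \eqref{h1}, its value at $x$ differs from its $\nu_\tau$-mean by at most $C\sqrt{\tau_0}\,e^{(K+C)T_*}\le e^{-T_*}$.
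\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{stab}}\label{s6}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{stab}]
Take $\gamma$ from Proposition \ref{metric}. For $\lambda\in[0,1]$, Yau's theorem gives a unique metric $\omega_\lambda=\tom+\ddb w_\lambda$ with $\omega_\lambda^n=e^{\lambda v+c_\lambda}\tom^n$, where $|c_\lambda|\le\sup|v|$. This is a continuous path from $\tom$ to $\omega'$. Put $\theta_\lambda=\sup|\ddb w_\lambda|_{\tom}$.

Suppose that $\theta_\lambda\le\frac12$. The form $Ric(\omega_\lambda)=Ric(\tom)-\lambda\ddb v$ is moderate, so $\omega_\lambda$ is moderate by Lemma \ref{reg}, uniformly in $\lambda$. Expanding the determinant gives $|\Delta_{\tom}w_\lambda|\le C(e^{-at}+\theta_\lambda^2)$. By Proposition \ref{hess},
$$\theta_\lambda\le\Lambda(e^{-at}+\theta_\lambda^2),\qquad\Lambda=e^{o(t)}.$$
For large $t$ this excludes the value $\theta_\lambda=2\Lambda e^{-at}$. Since $\theta_\lambda$ is continuous and vanishes at $\lambda=0$, it stays below that value up to $\lambda=1$.
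\end{proof}

\subsection{The rate along the flow}
For the flow, \eqref{MA} and Proposition \ref{pot} give
\begin{equation}\label{vol}
|\varphi-\psi|\le Ct^2e^{-t},\qquad v=\log\frac{\omega^n}{\tom^n}=\dot\varphi+O(t^2e^{-t}),
\end{equation}
and $v$ is moderate. Since $|\ddot\varphi|\le C$, interpolation in time gives $|\dot\varphi|\le Cte^{-t/2}$. So Theorem \ref{stab} already shows that, for large $t$,
\begin{equation}\label{first}
|\omega-\tom|_{\tom}\le e^{-t/3}.
\end{equation}
To reach the exponent $1$ we interpolate with higher time derivatives.

\begin{lem}\label{time}
For each $k$ we have $\sup_X|\partial_t^k\varphi|\le e^{o(t)}$.
\end{lem}
\begin{proof}
Let $Z=\dot\varphi+\varphi$. This function and all its time derivatives are moderate, and
\begin{equation}\label{Z}
\dot\omega=-\omega+\chi+\ddb Z,\qquad\dot Z=r+\tr_\omega\dot\omega.
\end{equation}
We prove by induction on $k\ge1$ that $|\partial_t^iZ|+|\partial_t^i\omega|_\omega\le e^{o(t)}$ for $i\le k$. This implies the lemma.

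By Proposition \ref{facts}, the functions $Z$, $\dot Z$ and $\Delta_\omega Z$ are bounded. By \eqref{first}, $|\Delta_{\tom}Z|\le C+Ce^{-t/3}|\ddb Z|$. Proposition \ref{hess} then gives $|\ddb Z|\le e^{o(t)}$, which is the case $k=1$.

Assume the statement for $k$, and let $q=\partial_t^kZ$. Differentiating \eqref{Z} gives
\begin{equation}\label{q}
\partial_t^{k+1}\omega=-\partial_t^k\omega+\ddb q,\qquad|(\partial_t-\Delta_\omega)q|\le e^{o(t)}.
\end{equation}
So it suffices to show that $B(t)=\sup_{X\times[1,t]}|\ddb q|_\omega$ is at most $e^{o(t)}$.

Fix $0<\delta<\frac13$ and a large $t$, and put $h=e^{-\delta t}$. Freeze the Laplacian $\Delta$ and the semigroup $P_\tau$ at the metric $\tom(t)$. For $t'\in[t-h,t]$, the case $k=1$ and \eqref{first} give $|\omega(t')-\tom(t)|_{\tom(t)}\le e^{o(t)}h$. Hence on this interval $p=(\partial_{t'}-\Delta)q$ satisfies $|p|\le e^{o(t)}(1+hB(t))$ and $|\Delta p|\le e^{CT_*}$. Duhamel's formula reads
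$$\Delta q(t)=\Delta P_hq(t-h)+\int_0^h\Delta P_\tau p(t-\tau)\,d\tau.$$
By \eqref{h3}, the integrand is bounded by the smaller of $C\tau^{-1}\sup|p|$ and $e^{CT_*}$. Thus $|\Delta q(t)|\le e^{o(t)}(h^{-1}+hB(t))$. Proposition \ref{hess} gives $|\ddb q(t)|_\omega\le e^{2\delta t}+\frac12B(t)$ for all large $t$, and therefore $B(t)\le Ce^{2\delta t}$. As $\delta$ is arbitrary, the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply the Landau-Kolmogorov inequality to $\varphi-\psi$ on $[t,t+1]$. By \eqref{vol} and Lemma \ref{time}, it gives $|\dot\varphi|\le e^{-(1-1/k)t+o(t)}$ for every $k$. Hence $|v|\le Ce^{-(1-\delta)t}$ for every $\delta>0$, and Theorem \ref{stab} gives \eqref{mainest}.

A flow started from another metric in $[\omega_0]$ lies in the same classes and has the same function $\psi$. Its metrics are moderate, after decreasing $\gamma$ if necessary, which does not affect Section \ref{s5}. The argument above shows that its volume form is $\big(1+O(e^{-(1-\delta)t})\big)\ep^re^\psi\Omega$. So Theorem \ref{stab} applies to it as well.

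For the examples, let $(\Sigma,\theta)$ be a compact Riemann surface with $Ric(\theta)=-\theta$. Take $\omega_0=h_0\theta$, where $h_0>0$ is nonconstant with mean $1$. Write $\omega=e^a\theta$ and $\tom=e^{\tilde a}\theta$. Both $a$ and $\tilde a$ are bounded, and
$$\partial_te^a=\Delta_\theta a+1-e^a,\qquad e^{\tilde a}-1-(1-\ep)\Delta_\theta\tilde a=\ep(h_0-1).$$
Multiply the first equation by $e^a-1$, which has mean zero, and use the Poincar\'e inequality. This gives $\|a\|_{L^2}=o(e^{-t})$. Multiply the second by $h_0-1$ and integrate by parts. This gives $\|\tilde a\|_{L^2}\ge C^{-1}e^{-t}$. So $\sup|a-\tilde a|\ge C^{-1}e^{-t}$ for large $t$. For general $m$ and $n$, take the product with $m-1$ copies of $(\Sigma,\theta)$ and a flat torus of dimension $n-m$. Both equations respect the product, and their solutions coincide on the new factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
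By Theorem \ref{main}, the distances, volumes and Rayleigh quotients of $\omega(t)$ and $\tom(t)$ agree up to a factor $1+O(e^{-(1-\delta)t})$. This remains true after rescaling both metrics. The Riemannian metric of $\tom(t)$ has Ricci curvature at least $-1$. So (1) follows from Gromov's precompactness theorem and \cite{CC}, (2) from the Bishop-Gromov inequality, and (3) from the min-max principle.
\end{proof}

\end{document}
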